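\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\al}{\alpha}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{\Large Fusion Rules for Compact Orbifolds of\\ Lattice Vertex Operator Algebras}
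\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every positive definite even lattice $L$ and every closed group $K$ of unitary automorphisms of $V_L$, finite or not, we classify the irreducible representations of the conformal net of $V_L^K$ and decompose their fusion products. The result holds for every completely rational net.
\end{abstract}

\section{Introduction}

Let $V_L$ be the vertex operator algebra of a positive definite even lattice $L$. Its unitary automorphisms form a compact Lie group $G_L$, and each closed subgroup $K\subset G_L$ has an orbifold $V_L^K$. When $L$ has rank one and $K$ is generated by a lift $\theta$ of $-1$, this is the charge conjugation orbifold $V_L^+$, whose fusion rules were found by Abe \cite{A2}. When $L$ is a root lattice and $K$ is the identity component of $G_L$, it is the $W$-algebra of central charge $\rank L$. In this paper we prove one fusion formula for all $L$ and all $K$.

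Finite groups have been studied extensively. Abe's theorem was extended to arbitrary rank in \cite{ADL} and to other involutions in \cite{E}. Further groups and the associated tensor categories are treated in \cite{GLM,GR,Li}. For any finite $K$ the orbifold is strongly rational \cite{Ri,Mc}, and its module category is the equivariantization of the category of twisted modules \cite{Mc}. The corresponding result for conformal nets is due to M\"uger \cite{Mu}; see also \cite{KLX}. Fusion rules of finite equivariantizations are given in \cite{BN}.

An infinite group produces a continuum of irreducible representations, and a fusion product need not be a direct sum. We therefore pass to Hilbert space completions, that is, to representations of the conformal net $\cA_L^K$ of $V_L^K$, where fusion products always exist. For finite $K$ this does not change the fusion rules (see Section \ref{S2.3}).

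Several cases with $K$ infinite are known. For $U(1)$ in rank one see \cite{BMT}. For $O(2)$, the intertwining operators were counted in \cite{A1}, and the tensor category of the net was recently found by Mar\'in-Salvador \cite{MS}. For $SO(3)$ one obtains the Virasoro net with $c=1$, where the products with a degenerate factor are in \cite{Re,RT}. Carpi \cite{C} and Xu \cite{X} showed that compact orbifolds can have continua of irreducible representations of infinite statistical dimension; Xu obtained them by restricting twisted representations. We know of no earlier general classification, nor of a decomposition of the product of two such representations when the identity component of $K$ is nonabelian.

Our result is as follows. The group $K$ permutes the irreducible twisted sectors $x$ of $\cA_L$, and the stabilizer $K_x$ acts projectively on the space of $x$. The multiplicity spaces $\Pi(x,\sigma)$ of these actions are exactly the irreducible representations of $\cA_L^K$, and
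\[
\Pi(x,\sigma)\boxtimes\Pi(y,\tau)\cong
\int^{\oplus}_{K_x\backslash K/K_y}\ \bigoplus_{z,\upsilon}
N_{(x,\sigma),\,k(y,\tau)}^{(z,\upsilon)}\ \Pi(z,\upsilon)\,dk ,
\]
where each $N$ is the dimension of the invariants of a compact group in a finite dimensional space (Theorem \ref{main}). For $K=\langle\theta\rangle$ in rank one this gives Abe's table. For the Virasoro representations $L(1,h)$ and real $p,q\notin\frac12\Z$ it gives
\begin{equation}\label{vir}
L(1,p^2)\boxtimes L(1,q^2)\cong\int^{\oplus}_{R(p,q)}L(1,r^2)\,dr ,
\end{equation}
where $R(p,q)$ is the set of $r>0$ such that $\cos2\pi r$ lies between $\cos2\pi(p+q)$ and $\cos2\pi(p-q)$. This selection rule occurs in physics, in the theory of Runkel and Watts \cite{RW} and in its interpretation as a continuous orbifold \cite{GS}. The general formula has the same shape as the one for the quantum double of a compact group \cite{KBM}.

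We explain the method. On each interval, a representation of the orbifold extends uniquely to a covariant representation of the original net. The obstruction to gluing these extensions around the circle is a representation of $C(K)$, which we construct from the multiplets of isometries of Doplicher and Roberts \cite{DR}. It replaces the finite grading of \cite{Mu}. In the irreducible case it is supported on one conjugacy class, and Mackey's theory \cite{Ma} applies. This requires a finiteness theorem for sectors twisted by an element $g$ of infinite order. We obtain it by writing $g\otimes g^{-1}$ as a product of two involutions. Finally, we construct an explicit unitary that turns a fusion product over the orbifold into an integral over $K$ of products of twisted sectors.

Two limits of the result should be stated. First, for infinite $K$ we decompose fusion products and do not count algebraic intertwining operators, which is a different question. Second, the numbers $N$ involve the action of a stabilizer on a multiplicity space of twisted sectors. For arbitrary lattices we compute the dimension of this space and reduce its character to finite orbifolds. We evaluate the action only in the cases of Sections \ref{S3.5} and \ref{S3.6}.

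Section \ref{S2} treats nets and their twisted sectors. The representations $\Pi(x,\sigma)$ are defined in Section \ref{S3.1}. The main theorem is stated in Section \ref{S3.2} and proved in Sections \ref{S3.3} and \ref{S3.4}. Section \ref{S3.5} applies it to $V_L^+$, and Section \ref{S3.6} to Virasoro and $W$-algebras.

\section{Preliminaries}\label{S2}

Section \ref{S2.1} lists the facts on conformal nets that we use. Section \ref{S2.2} proves the finiteness theorem for twisted sectors, and Section \ref{S2.3} describes these sectors for lattices. All Hilbert spaces are separable, and representations of compact groups are unitary and strongly continuous.

\subsection{Nets, representations and fusion products}\label{S2.1}

Let $\cA$ be an irreducible diffeomorphism covariant conformal net on $S^1=\R\cup\{\infty\}$, with vacuum Hilbert space $\cH$. The algebras $\cA(J)$ are type III factors, and $\cA(J)'=\cA(J')$, where $J'$ is the complementary interval. We assume that $\cA$ is \emph{completely rational}: it is split, strongly additive and of finite $\mu$-index \cite{KLM}.

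The group $\Aut\cA$ is compact and metrizable \cite{DL}. We write $U_g$ for the unitary by which $g\in\Aut\cA$ acts on $\cH$, and $\al_g(a)=U_gaU_g^*$. Fix a closed subgroup $K$, and set
\[
\cB(J)=\cA(J)^K,\qquad I=(-1,1),\qquad M=\cA(I),\qquad N=\cB(I).
\]
Let $u=(u_{ij})$ be a unitary matrix representation of $K$. Elements $a_i$ form a \emph{$u$-multiplet} if $\al_g(a_i)=\sum_ja_ju_{ji}(g)$. A multiplet $\psi_i$ is \emph{complete} if $\psi_i^*\psi_j=\delta_{ij}$ and $\sum_i\psi_i\psi_i^*=1$. The following results are known.

\begin{thm}\label{facts}
{\rm(1) (\cite{KLM})} Every representation of $\cA$ is a direct sum of irreducible ones. These form finitely many equivalence classes, and each has a conjugate. The net $\cA\otimes\cA$ is also completely rational.

\noindent{\rm(2) (\cite{X})} The conformal net $\cB=\cA^K$ on $\cH^K$ is strongly additive.

\noindent{\rm(3) (\cite{X,ILP})} The action of $K$ on each $\cA(J)$ is minimal. Hence $\cA(J)$ contains a complete $u$-multiplet for every $u$.

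\noindent{\rm(4) (\cite{DL})} If $\bar J\subset J_1$, there is a $K$-invariant type I factor between $\cA(J)$ and $\cA(J_1)$.
\end{thm}

If $a_i$ is a $u$-multiplet and $\psi_i$ a complete one, then
\begin{equation}\label{mult}
a_i=b\psi_i,\qquad\text{where } b=\sum_ja_j\psi_j^*\text{ is $K$-invariant.}
\end{equation}
Multiplets span a weakly dense subalgebra, so
\begin{equation}\label{gen}
\cA(J_1)=\cB(J_1)\vee\cA(J)\qquad\text{for }J\subset J_1 .
\end{equation}

A representation of $\cB$ is a compatible family of normal unital representations of the algebras $\cB(J)$. By strong additivity, an operator intertwines two representations as soon as it intertwines the actions of $N$ and $\cB(I')$.

We recall the fusion product of nonzero representations $(\pi_1,\cK_1)$ and $(\pi_2,\cK_2)$. Since $\cB(I')$ has type III, there is a $\cB(I')$-linear unitary $v:\cH^K\to\cK_2$. If $Y$ commutes with $\pi_2(\cB(I'))$, then $v^*Yv$ is the restriction of a unique element $\kappa(Y)\in N$. The product $\pi_1\boxtimes\pi_2$ acts on $\cK_1$ by
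\begin{equation}\label{prod}
b\mapsto\pi_1\kappa\pi_2(b)\quad(b\in N),\qquad b\mapsto\pi_1(b)\quad(b\in\cB(I')).
\end{equation}
Self-intertwiners $Y_1$ of $\pi_1$ and $Y_2$ of $\pi_2$ act on it by $Y_1$ and $\pi_1\kappa(Y_2)$. This is the usual composition of localized endomorphisms, or equivalently Connes fusion.

\subsection{Twisted sectors}\label{S2.2}

Cover $S^1$ by the charts $O_0=\R$ and $O_\infty=S^1\setminus\{0\}$. They meet in the open half-lines $\R_-$ and $\R_+$. A \emph{representation on} an open set $O$ is a compatible family of normal unital representations of the $\cA(J)$ with $\bar J\subset O$.

\begin{dfn}
Let $g\in\Aut\cA$. A \emph{$g$-twisted representation} consists of representations $\pi_0$ on $O_0$ and $\pi_\infty$ on $O_\infty$, in one Hilbert space, such that $\pi_0=\pi_\infty$ on $\R_-$ and $\pi_0=\pi_\infty\al_g$ on $\R_+$.

A \emph{$g$-soliton} is a locally normal unital endomorphism of $\bigcup_{\bar J\subset\R}\cA(J)$ that is the identity to the left of $I$ and equals $\al_g$ to the right of $I$.
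\end{dfn}

The two notions are equivalent in the usual way (cf.\ \cite{Mu}). Identify the space of a nonzero twisted representation with $\cH$ so that $\pi_\infty$ is the identity on $\cA(I')$. Then $\pi_0$ is a soliton, by strong additivity and duality. Conversely, diffeomorphisms supported in bounded intervals transport a soliton into any bounded interval. Transporting it into small neighbourhoods of $0$ defines $\pi_\infty$. In the same way, $1$-twisted representations of $\cA$ or of $\cB$ are just representations. In particular, for $g\in K$ a $g$-twisted representation restricts to a representation of $\cB$.

A soliton maps $M$ into $M$, and intertwiners between solitons with the same twist lie in $M$. The composite of a $g$-soliton and an $h$-soliton is a $gh$-soliton. If $\rho$ is a $g$-soliton, then $\al_k\rho\al_k^{-1}$ is a $kgk^{-1}$-soliton. We call a soliton \emph{dualizable} if it has a conjugate soliton. It is then a finite sum of irreducible dualizable solitons. By \cite{Mu}, the dualizable solitons for a finite group of automorphisms form a faithfully graded braided crossed fusion category.

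Let $X_g$ be the set of equivalence classes of irreducible $g$-solitons, which we call \emph{$g$-twisted sectors}. We write $\rho_x$ for a representative of $x$, and $kx$ for the class of $\al_k\rho_x\al_k^{-1}$. For $x\in X_g$, $y\in X_h$ and $z\in X_{gh}$, set
\[
\cV_{xy}^z=\Hom(\rho_z,\rho_x\rho_y).
\]

\begin{pro}\label{finite}
For every $g\in\Aut\cA$, the set $X_g$ is finite and nonempty, and every $g$-twisted representation is a direct sum of irreducible ones. The spaces $\cV_{xy}^z$ are finite dimensional.
\end{pro}

\begin{proof}
Call $g$ \emph{good} if a dualizable $g$-soliton $\rho$ exists. Elements of finite order are good, and so are products of good elements. If $g$ is good, any $g$-soliton $\pi$ is contained in $(\pi\bar\rho)\rho$, and $\pi\bar\rho$ is untwisted. By Theorem \ref{facts}(1), $\pi$ is then a direct sum of irreducible dualizable solitons from a fixed finite list.

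Now let $g$ be arbitrary, and let $f$ be the flip of $\cA\otimes\cA$. Then
\[
g\otimes g^{-1}=\bigl((g\otimes1)f(g\otimes1)^{-1}\bigr)\,f
\]
is a product of two involutions, so it is good for $\cA\otimes\cA$. Restrict a nonzero $(g\otimes g^{-1})$-twisted representation to the two factors. This shows that a nonzero $g$-twisted representation exists, and it gives a nonzero $g^{-1}$-twisted representation $\pi_2$.

For any nonzero $g$-twisted $\pi$, the representation $\pi\otimes\pi_2$ is a direct sum of irreducible ones. Its commutant is the tensor product of the commutants of $\pi$ and $\pi_2$, so both of these are atomic. Hence $\pi$ and $\pi_2$ are direct sums of irreducible representations, and we may take $\pi_2$ irreducible. Then $\pi\mapsto\pi\otimes\pi_2$ embeds $X_g$ in a finite set.

Finally, the tensor product of $\rho_x\rho_y$ with a suitable soliton is a composite of two dualizable solitons of $\cA\otimes\cA$. Its commutant is finite dimensional, and hence so is that of $\rho_x\rho_y$.
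\end{proof}

\subsection{The net of $V_L$ and its twisted sectors}\label{S2.3}

The fields of $V_L$ generate a completely rational net $\cA_L$ on the completion of $V_L$. Its sectors are the completions of the modules $V_{\lambda+L}$, and they compose as the group $A=L^\circ/L$, where $L^\circ$ is the dual lattice \cite{DX,G}. We have $\Aut\cA_L=G_L$, and $\cA_L^K$ is the net of $V_L^K$ \cite{CKLW}.

For finite $K$, the unitary vertex operator algebra $V_L^K$ is strongly rational \cite{Ri,Mc}. By \cite{O}, completion is then a braided tensor equivalence from its modules to the finite index representations of $\cA_L^K$. The multiplicities in fusion products are therefore the dimensions of spaces of intertwining operators, as in \cite{A2}. This comparison is not used in the proof of the main theorem.

Every element of the identity component $G_L^0$ has the form $e^{i\xi(0)}$ with $\xi\in(V_L)_1$ hermitian \cite{DN1}. Choose a smooth real function $\varphi$ on $\R$ that is $0$ on the left and $1$ on the right, with $\varphi'$ supported in $I$. For $a\in\cA_L(J)$ set
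\[
\iota_\xi(a)=e^{i\xi(f)}ae^{-i\xi(f)},
\]
where $\xi(f)$ is the smeared current and $f\in C^\infty(S^1,\R)$ equals $\varphi$ on $J$. This is an $e^{i\xi(0)}$-soliton with inverse $\iota_{-\xi}$. It commutes with every automorphism that fixes $\xi$.

The group $G_L$ acts on $A$ through $G_L/G_L^0$. Put $A_g=(1-g)A$.

\begin{pro}\label{lattice}
Let $\cA=\cA_L$ and $g,h\in G_L$.

\noindent{\rm(1)} The group $A$ acts transitively on $X_g$ by composition, with stabilizer $A_g$.

\noindent{\rm(2)} For $x\in X_g$ and $y\in X_h$, the sectors $z$ with $\cV_{xy}^z\ne0$ form one orbit of $A_g+A_h$. For these sectors,
\[
\dim\cV_{xy}^z=\frac{\sqrt{|A_g|\,|A_h|\,|A_{gh}|}}{|A_g+A_h|}.
\]
\end{pro}

\begin{proof}
Write $g=e^{i\xi(0)}f$ with $f$ of finite order, and let $\rho$ be an irreducible dualizable $f$-soliton. Then $\iota_\xi\rho$ is irreducible and dualizable. The first paragraph of the preceding proof shows that every element of $X_g$ has the form $a\iota_\xi\rho$ with $a\in A$.

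Transporting $a$ to the left and to the right of $I$ gives $xa\cong ax$ and $xa\cong g(a)x$. Hence the stabilizer of $\iota_\xi\rho$ equals that of $\rho$, and it contains $A_f=A_g$. For $f$ of finite order, $|X_f|$ is the number of untwisted sectors fixed by $f$ \cite[Proposition 2.1]{GR}. This number is $|A/A_f|$, which proves (1).

By Frobenius reciprocity, $\bar xx\cong x\bar x\cong\bigoplus_{a\in A_g}a$. Thus
\[
\dim\Hom(axy,xy)=|(a+A_g)\cap A_h|,
\]
which vanishes unless $a\in A_g+A_h$. Moreover $axy\cong xy$ for all $a\in A_g+A_h$. So the constituents of $xy$ form one orbit of this group and have a common multiplicity $m$. Taking $a=0$ gives $m^2\,[A_g+A_h:A_{gh}]=|A_g\cap A_h|$, which is (2).
\end{proof}

\section{Fusion rules for compact orbifolds}\label{S3}

We first define the representations and the numbers that enter the main theorem. After stating the theorem, we prove its two parts in turn. The last two subsections contain the applications. Unless a lattice is mentioned, $\cA$ is any net as in Section \ref{S2.1}.

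\subsection{Decompositions of twisted sectors as representations of $\cA^K$}\label{S3.1}

Let $X$ be the disjoint union of the sets $X_g$ for $g\in K$. Let $Z_g$ be the centralizer of $g$ in $K$, and $K_x\subset Z_g$ the stabilizer of $x\in X_g$. Define
\[
\hat K_x=\{(s,V)\in Z_g\times U(\cH)\mid V\rho_x(a)V^*=\rho_x(\al_s(a))\text{ for all }a\}.
\]
We call $V$ a \emph{lift} of $s$.

\begin{lem}\label{ext}
The group $K_x$ is open in $Z_g$, and $\hat K_x$ is a compact central extension of $K_x$ by $U(1)$. Every lift of $s$ has the form $wU_s$ with $w\in M$.
\end{lem}

\begin{proof}
The group $\hat K_x$ is closed in a Polish group. Its projection to $Z_g$ has image $K_x$ and, by irreducibility, kernel $U(1)$. So $K_x$ is an analytic set, hence measurable. It has finite index in $Z_g$ by Proposition \ref{finite}, so it has positive measure and is open. By the open mapping theorem for Polish groups, $\hat K_x/U(1)\cong K_x$ topologically. Thus $\hat K_x$ is compact.

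Since $s$ commutes with $g$, conjugation by $V$ equals $\al_s$ on both sides of $I$. Hence $VU_s^*\in\cA(I')'=M$.
\end{proof}

Let $\Irr_x$ be the set of classes of irreducible representations of $\hat K_x$ in which $U(1)$ acts by scalar multiplication. Write $\cH_x$ for $\cH$ with the twisted representation $\rho_x$. On this space $\hat K_x$ commutes with $\cB$, so
\begin{equation}\label{dec}
\cH_x=\bigoplus_{\sigma\in\Irr_x}\sigma\otimes\Pi(x,\sigma),\qquad
\Pi(x,\sigma)=\Hom_{\hat K_x}(\sigma,\cH_x),
\end{equation}
where each $\Pi(x,\sigma)$ is a representation of $\cB$. For $k\in K$, conjugation by $U_k$ carries $\hat K_x$ to $\hat K_{kx}$. This defines an action $k(x,\sigma)=(kx,k\sigma)$ of $K$ on the pairs.

Let $s\in K_x\cap K_y$ have lifts $V$ for $x$ and $V'=w'U_s$ for $y$. Then
\begin{equation}\label{star}
V\star V'=\rho_x(w')V
\end{equation}
implements $\al_s$ in the representation $\rho_x\rho_y$, and it depends multiplicatively on $(V,V')$. If $s$ also fixes $z$, with lift $V''$, then $(V,V',V'')$ acts on $\cV_{xy}^z$ by
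\begin{equation}\label{act}
t\mapsto(V\star V')\,t\,V''^{*}.
\end{equation}
Let $\sigma\in\Irr_x$, $\tau\in\Irr_y$ and $\upsilon\in\Irr_z$. The induced action on $\Hom(\sigma\otimes\tau,\cV_{xy}^z\otimes\upsilon)$ does not depend on the lifts. We set
\begin{equation}\label{N}
N_{(x,\sigma),(y,\tau)}^{(z,\upsilon)}
=\dim\Hom_{K_x\cap K_y\cap K_z}\bigl(\sigma\otimes\tau,\ \cV_{xy}^z\otimes\upsilon\bigr).
\end{equation}
This integer is the Haar integral of a product of four characters.

For lattices, the character of \eqref{act} already occurs in finite orbifolds. Elements of finite order are dense in a compact Lie group, so it suffices to consider these.

\begin{pro}\label{reduce}
Let $\cA=\cA_L$, and let $s\in K_x\cap K_y\cap K_z$ have finite order. There are a finite subgroup $F\subset G_L$ containing $s$, sectors $x_0,y_0,z_0$ twisted by elements of $F$, and $s$-invariant currents $\xi,\eta$, such that
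\[
x=\iota_\xi x_0,\qquad y=y_0\iota_\eta,\qquad z=\iota_\xi z_0\iota_\eta .
\]
The map $\iota_\xi:\cV_{x_0y_0}^{z_0}\to\cV_{xy}^z$ is an isomorphism. It carries the action of the lifts $(wU_s,w'U_s,w''U_s)$ to that of $(\iota_\xi(w)U_s,\,w'U_s,\,\iota_\xi(w'')U_s)$.
\end{pro}

\begin{proof}
The centralizer $C$ of $s$ in $G_L$ has a finite subgroup $F$ that meets all its components \cite[Lemme 5.11]{BS}. We may adjoin the central element $s$ to $F$. The twists $g,h$ of $x,y$ lie in $C$. Write $g=e^{i\xi(0)}f$ and $h=f'e^{i\eta(0)}$, with $f,f'\in F$ and with $\xi,\eta$ fixed by $s$. Since $\iota_\xi$ and $\iota_\eta$ are invertible, this defines $x_0,y_0,z_0$ and the isomorphism. Both solitons commute with $\al_s$. The last assertion follows by applying $\iota_\xi$ to \eqref{act}, written as $t\mapsto\rho_{x_0}(w')\,w\,\al_s(t)\,w''^*$.
\end{proof}

\subsection{Main Theorem}\label{S3.2}

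\begin{thm}\label{main}
Let $\cA$ be the net of $V_L$ for a positive definite even lattice $L$, or more generally any completely rational conformal net. Let $K$ be any closed subgroup of $\Aut\cA$.

\noindent{\rm(1)} The representations $\Pi(x,\sigma)$ of $\cA^K$, for $x\in X$ and $\sigma\in\Irr_x$, are nonzero and irreducible. Two of them are equivalent if and only if their labels lie in the same $K$-orbit. Every factor representation of $\cA^K$ is a multiple of one of them. In particular $\cA^K$ is of type I and has no other irreducible representations.

\noindent{\rm(2)} For $x\in X_g$, $y\in X_h$, $\sigma\in\Irr_x$ and $\tau\in\Irr_y$,
\begin{equation}\label{fusion}
\Pi(x,\sigma)\boxtimes\Pi(y,\tau)\cong
\int^{\oplus}_{K_x\backslash K/K_y}\ \bigoplus_{z}\ \bigoplus_{\upsilon\in\Irr_z}
N_{(x,\sigma),\,k(y,\tau)}^{(z,\upsilon)}\ \Pi(z,\upsilon)\,dk .
\end{equation}
Here $dk$ is the image of Haar measure, $z$ runs over representatives of the orbits of $K_x\cap K_{ky}$ in the finite set $X_{gkhk^{-1}}$, and the multiplicities are given by \eqref{N}.
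\end{thm}

\subsection{Classification of irreducible representations}\label{S3.3}

We begin with one interval. A \emph{covariant $\cA(J)$-module} is a normal unital representation $(\pi,\cK)$ of $\cA(J)$, together with a representation $W$ of $K$ such that $W_s\pi(a)W_s^*=\pi(\al_s(a))$.

\begin{lem}\label{morita}
The functor $\cK\mapsto\cK^K$ is an equivalence from covariant $\cA(J)$-modules to normal $\cB(J)$-modules. The space $\cA(J)\cK^K$ is dense in $\cK$.
\end{lem}

\begin{proof}
Suppose that vectors $\xi_i\in\cK$ transform by $u$, and let $\psi_i$ be a complete $\bar u$-multiplet. Then $\xi=\sum_i\psi_i\xi_i$ is invariant and $\xi_i=\psi_i^*\xi$. This proves the density.

Let $E:\cA(J)\to\cB(J)$ be the average over $K$. For invariant vectors $\xi_i$,
\[
\Bigl\|\sum_ia_i\xi_i\Bigr\|^2=\sum_{i,j}\langle E(a_j^*a_i)\xi_i,\xi_j\rangle ,
\]
and the matrix $(E(a_j^*a_i))$ is positive. Hence a bounded $\cB(J)$-linear map $t$ between spaces of invariants extends uniquely to a bounded morphism $\sum a_i\xi_i\mapsto\sum a_it\xi_i$. Finally, every nonzero normal module of the type III factor $\cB(J)$ is isomorphic to $\cH^K$.
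\end{proof}

A \emph{covariant pair} is a Hilbert space $\cK$ with a representation $W$ of $K$ and with covariant representations $\pi_0$ on $O_0$ and $\pi_\infty$ on $O_\infty$, such that
\[
\pi_0=\pi_\infty\text{ on }\cA(J)\text{ for }\bar J\subset\R_-,\qquad
\pi_0=\pi_\infty\text{ on }\cB(J)\text{ for }\bar J\subset\R_+ .
\]
Its invariants $\cK^K$ form a representation of $\cB$.

\begin{pro}\label{pairs}
The functor $\cK\mapsto\cK^K$ is an equivalence from covariant pairs to representations of $\cB$.
\end{pro}

\begin{proof}
Fix an interval $J_-$ with closure in $\R_-$. The intervals containing $J_-$ are cofinal in each of $O_0$, $O_\infty$ and $\R_-$. For each such interval $J$, Lemma \ref{morita} extends an intertwiner between spaces of invariants to a morphism of covariant $\cA(J)$-modules. By uniqueness, this extension is the one obtained from $J_-$. So the functor is fully faithful.

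Given a representation of $\cB$, let $\cK$ be the corresponding covariant $\cA(J_-)$-module. For $J\supset J_-$, the corresponding covariant $\cA(J)$-module is also a covariant $\cA(J_-)$-module with the same invariants. It is therefore canonically identified with $\cK$. These identifications are compatible, so they define $\pi_0$ and $\pi_\infty$ on $\cK$, equal on $\R_-$.

Let $b\in\cB(J)$ with $\bar J\subset\R_+$. The operators $\pi_0(b)$ and $\pi_\infty(b)$ agree on $\cK^K$, and both commute with $\cA(J_-)$. By density they are equal.
\end{proof}

The next proposition measures the difference between $\pi_0$ and $\pi_\infty$ on $\R_+$.

\begin{pro}\label{mono}
For every covariant pair there is a unital $*$-homomorphism $m$ from $C(K)$ to the center of the von Neumann algebra generated by $\pi_0$ and $\pi_\infty$, such that
\begin{equation}\label{twist}
\pi_0(a_i)=\sum_j\pi_\infty(a_j)\,m(u_{ji})
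\end{equation}
for every $u$-multiplet $a_i\in\cA(J)$ with $\bar J\subset\R_+$. It is intertwined by morphisms of covariant pairs, and
\begin{equation}\label{cov}
W_s\,m(f)\,W_s^*=m\bigl(f(s^{-1}\cdot s)\bigr).
\end{equation}
\end{pro}

\begin{proof}
Let $J_0\ni0$ and $J_\infty\ni\infty$ be disjoint intervals. By \eqref{gen} and strong additivity, $\cA(J_\infty)$ is generated by the $\cA(J)$ with $\bar J\subset J_\infty\cap\R_-$ and the $\cB(J)$ with $\bar J\subset J_\infty\cap\R_+$. On these algebras $\pi_\infty=\pi_0$. Locality therefore gives
\begin{equation}\label{loc}
[\pi_0(\cA(J_0)),\pi_\infty(\cA(J_\infty))]=0 .
\end{equation}

Choose a complete $u$-multiplet $\psi_i$ in an interval with closure in $\R_+$, and put
\[
m^u_{ji}=\pi_\infty(\psi_j)^*\pi_0(\psi_i).
\]
The matrix $m^u$ is unitary. By \eqref{mult}, two choices of $\psi$ differ by an invariant unitary, on which $\pi_0$ and $\pi_\infty$ agree. So $m^u$ depends neither on the multiplet nor on the interval.

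Take $\psi$ in $J_\infty\cap\R_+$. Then \eqref{loc} and locality show that $m^u_{ji}$ commutes with $\pi_0(\cA(J_0))$. Taking $\psi$ in $J_0\cap\R_+$ shows likewise that it commutes with $\pi_\infty(\cA(J_\infty))$. Either interval may be arbitrarily large in its chart, so the entries $m^u_{ji}$ are central.

If $\phi_k$ is a complete $u'$-multiplet, the products $\psi_i\phi_k$ form a complete $(u\otimes u')$-multiplet. Centrality then gives $m^{u\otimes u'}=m^u\otimes m^{u'}$. If $t:u\to u'$ is an intertwiner, the element $\sum\phi_kt_{ki}\psi_i^*$ is invariant, and hence $tm^u=m^{u'}t$.

By Tannaka duality, each character of the commutative $C^*$-algebra generated by the entries sends $m^u$ to $u(g)$, for a unique $g\in K$ independent of $u$. This is a continuous map from the spectrum to $K$, and it defines $m$ with $m(u_{ji})=m^u_{ji}$.

Equation \eqref{twist} holds for complete multiplets by definition, and for all multiplets by \eqref{mult}. The definition also shows that morphisms intertwine $m$, and that $W_sm^uW_s^*=u(s)^{-1}m^uu(s)$. The last identity is \eqref{cov}.
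\end{proof}

We say that a covariant pair is \emph{supported at $g$} if $m$ factors through the continuous functions on the conjugacy class of $g$. For a closed subgroup $Z\subset Z_g$, a $g$-twisted representation is \emph{$Z$-covariant} if it is equipped with a representation of $Z$ that implements $\al|_Z$.

\begin{lem}\label{induce}
Induction from $Z_g$ to $K$ is an equivalence from $Z_g$-covariant $g$-twisted representations to covariant pairs supported at $g$. It identifies $Z_g$-invariants with $K$-invariants as representations of $\cB$.
\end{lem}

\begin{proof}
Let $(\cK^1,\pi^1_0,\pi^1_\infty,W^1)$ be a $Z_g$-covariant $g$-twisted representation. The induced pair consists of the square integrable functions $f:K\to\cK^1$ with $f(kc)=(W^1_c)^{-1}f(k)$ for $c\in Z_g$. The group $K$ acts by left translation, and
\begin{equation}\label{ind}
(\pi_\nu(a)f)(k)=\pi^1_\nu(\al_k^{-1}(a))f(k)\qquad(\nu=0,\infty).
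\end{equation}
Here $m(u_{ji})$ is multiplication by $u_{ji}(kgk^{-1})$, so the pair is supported at $g$. Its invariants are the constant functions, which gives the last assertion.

A morphism of induced pairs intertwines $W$ and $m$. By Mackey's imprimitivity theorem it is a constant $Z_g$-equivariant operator. The function $k\mapsto\pi^1_\nu(\al_k^{-1}(a))$ is weakly continuous, so this operator intertwines $\pi_\nu$ exactly when it intertwines $\pi^1_\nu$. Thus induction is fully faithful.

Conversely, let a pair be supported at $g$. By \eqref{cov} and the imprimitivity theorem, $(W,m)$ is induced from a representation $(\cK^1,W^1)$ of $Z_g$. Each $\pi_\nu(a)$ commutes with $m$, so it is given by a bounded measurable function $K\to B(\cK^1)$. We must evaluate these functions at $1$ and obtain a normal representation.

Let $\bar J\subset J_1$ and $\bar J_1\subset O_\nu$. Take a $K$-invariant type I factor $F$ between $\cA(J)$ and $\cA(J_1)$, and let $F_c$ be its ideal of compact operators. The action of $K$ on $F_c$ is pointwise norm continuous. For $a\in F_c$, covariance shows that the left translates of the function $\pi_\nu(a)$ vary norm continuously. This function therefore has a norm continuous representative. Its value at $1$ defines a representation $\pi^1_\nu$ of $F_c$ that satisfies \eqref{ind}.

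The representation $\pi^1_\nu$ is nondegenerate. Indeed, its null space is $Z_g$-invariant and induces a null space for $\pi_\nu(F_c)$, whereas $\pi_\nu$ is normal and unital. So $\pi^1_\nu$ extends to a normal representation of $F$, and \eqref{ind} persists by normality.

By weak continuity, \eqref{ind} determines $\pi^1_\nu$ on $\cA(J)$ uniquely. Hence these representations are compatible as $J$ varies, they are $Z_g$-covariant, and $\pi^1_0=\pi^1_\infty$ on $\R_-$. Evaluating \eqref{twist} at $k=1$ gives $\pi^1_0=\pi^1_\infty\al_g$ on multiplets in $\R_+$. By normality this holds on all of $\R_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
By Proposition \ref{pairs} we may work with covariant pairs. For a class function $f$, the operator $m(f)$ is an endomorphism of the pair by \eqref{cov}, and it is intertwined by all morphisms. Continuous class functions separate conjugacy classes. Hence a pair whose endomorphism algebra is a factor is supported at some $g$. Also, there is no nonzero morphism between pairs supported at nonconjugate elements. By Lemma \ref{induce}, it remains to classify the $Z_g$-covariant $g$-twisted representations.

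By Proposition \ref{finite}, such a representation has the form $\bigoplus_{x\in X_g}\cH_x\otimes\mathcal M_x$, and $Z_g$ permutes the finitely many summands. Each orbit is induced from the $K_x$-covariant representation $\cH_x\otimes\mathcal M_x$ at one of its points. Since $\cH_x$ is irreducible, the $K_x$-covariant structures on this space are exactly
\[
s\mapsto V\otimes\bar\sigma(s,V),
\]
where $\sigma$ is a representation of $\hat K_x$ in which $U(1)$ acts by scalar multiplication. Morphisms correspond to intertwiners of the representations $\bar\sigma$.

The group $\hat K_x$ is compact. So every object is a direct sum of irreducible ones, and these are labelled by the $Z_g$-orbits of pairs $(x,\sigma)$ with $x\in X_g$ and $\sigma\in\Irr_x$. The invariants of the object labelled $(x,\sigma)$ are
\[
(\cH_x\otimes\bar\sigma)^{K_x}=\Pi(x,\sigma).
\]
Taking invariants is an equivalence, so all the assertions follow.
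\end{proof}

\subsection{Decomposition of fusion products}\label{S3.4}

We first fuse two whole twisted sectors, regarded as representations of $\cB$. The group $\hat K_x\times\hat K_y$ acts on the result by self-intertwiners.

\begin{pro}\label{whole}
There is a unitary equivalence of representations of $\cB$
\[
\cH_x\boxtimes\cH_y\cong L^2(K,\cH)=\int_K^\oplus\bigl(\rho_x\,\al_k\rho_y\al_k^{-1}\bigr)\big|_{\cB}\,dk .
\]
Under it, $(s,V)\in\hat K_x$ and $(t,wU_t)\in\hat K_y$ act respectively by
\begin{equation}\label{two}
f(k)\mapsto Vf(s^{-1}k),\qquad f(k)\mapsto\rho_x(\al_k(w))f(kt).
\end{equation}
\end{pro}

\begin{proof}
On $\cH_y=\cH$ the algebra $\cB(I')$ acts in its defining representation. Choose $v:\cH^K\to\cH$, and hence $\kappa$, as in \eqref{prod}. Then $\kappa$ is defined on $M$ and on the operators $U_t$.

Write $(L_sf)(k)=f(s^{-1}k)$ and $(R_tf)(k)=f(kt)$. The space $L^2(K,\cH)=\cH\otimes L^2(K)$ is a covariant module for $\cA(I')=M'$, with $s$ acting by $U_s\otimes L_s$. Its invariants are the functions $k\mapsto U_k\eta$ with $\eta\in\cH$. By Lemma \ref{morita}, $v$ extends to a unitary of covariant modules
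\[
T:\cH\to L^2(K,\cH),\qquad T(a'\xi)(k)=a'U_kv\xi\qquad(a'\in M',\ \xi\in\cH^K).
\]
Since $\kappa(Y)\in N$ commutes with $M'$, we have $T(\kappa(Y)a'\xi)(k)=a'U_kYv\xi$. Taking $Y=w\in M$ and $Y=U_t$ gives
\begin{equation}\label{T1}
(T\kappa(w)T^*f)(k)=\al_k(w)f(k),\qquad T\kappa(U_t)T^*=1\otimes R_t .
\end{equation}

As $T$ is $M'$-linear, it is a column with entries in $M$ with respect to an orthonormal basis of $L^2(K)$. Its equivariance reads
\begin{equation}\label{T2}
(\al_s\otimes\id)(T)=(1\otimes L_s^{-1})T .
\end{equation}
The endomorphism $\rho_x$ of $M$ is normal and unital. Hence $T_x=(\rho_x\otimes\id)(T)$ is again an $M'$-linear unitary. Applying $\rho_x\otimes\id$ to \eqref{T1}, we obtain
\begin{equation}\label{T3}
\bigl(T_x\,\rho_x\kappa(wU_t)\,T_x^*f\bigr)(k)=\rho_x(\al_k(w))f(kt)\qquad(w\in M,\ t\in K).
\end{equation}

Take $t=1$ and $w=\rho_y(b)$ with $b\in N$, and note that $\al_k^{-1}(b)=b$. Then $T_x$ carries the action \eqref{prod} of $N$ to the stated direct integral. It also intertwines $\cB(I')$, so it is an equivalence of representations.

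Equation \eqref{T3} gives the action of $\hat K_y$ as well. For $(s,V)\in\hat K_x$, equation \eqref{T2} yields
\[
(V\otimes1)T_xV^*=(\rho_x\al_s\otimes\id)(T)=(1\otimes L_s^{-1})T_x .
\]
Thus $T_xVT_x^*=V\otimes L_s$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By \eqref{dec} and Proposition \ref{whole},
\[
\Pi(x,\sigma)\boxtimes\Pi(y,\tau)\cong
L^2\bigl(K,\Hom(\sigma\otimes\tau,\cH)\bigr)^{K_x\times K_y}.
\]
These are the invariant sections of an equivariant Hilbert bundle over $K$. The compact group $K_x\times K_y$ acts on the base by left and right translations, and $\cB$ acts fibrewise.

Choose a Borel section of $K\to K_x\backslash K/K_y$. After averaging, an invariant section is strictly equivariant on an invariant set of full measure, and its pointwise norm is constant on orbits. Restriction to the Borel section therefore identifies the invariant sections with the direct integral of the invariants of the stabilizers in the fibres (cf.\ \cite{Ma}).

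The stabilizer of $k$ consists of the pairs $(s,t)$ with $s=ktk^{-1}$. It is thus isomorphic to $S_k=K_x\cap K_{ky}$. Represent $ky$ by $\al_k\rho_y\al_k^{-1}$. A lift $wU_t$ for $y$ then becomes the lift $V'=\al_k(w)U_s$ for $ky$. By \eqref{two}, the stabilizer acts on $\cH$ through
\[
\rho_x(\al_k(w))V=V\star V'.
\]
So the integrand at $k$ is $\Hom_{S_k}(\sigma\otimes k\tau,\cH)$, where $\cH$ carries the soliton $\rho_x\rho_{ky}$ and the action \eqref{star}.

This soliton decomposes as $\bigoplus_z\cV_{x,ky}^z\otimes\cH_z$, and $S_k$ permutes the summands. The subgroup $S_k\cap K_z$ acts on the summand of $z$ by the tensor product of \eqref{act} and $V''$. Hence the integrand is
\[
\bigoplus_{z\bmod S_k}\Hom_{S_k\cap K_z}\bigl(\sigma\otimes k\tau,\ \cV_{x,ky}^z\otimes\cH_z\bigr).
\]
Substituting \eqref{dec} for $\cH_z$ gives \eqref{fusion}.
\end{proof}

\subsection{Fusion rules for $V_L^+$}\label{S3.5}

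We check that Theorem \ref{main} recovers the main theorem of \cite{A2}. Let $L=\Z\beta$ with $\langle\beta,\beta\rangle=2n$, and let $K=\{1,\theta\}$. Then $A=\Z/2n$ and $A_\theta=2A$. By Proposition \ref{lattice} there are two twisted sectors $T_i$, $i\in\Z/2$, with $r\,T_i=T_{i+r}$. All spaces $\cV_{xy}^z$ have dimension at most one.

Part (1) of the theorem gives the list of \cite{DN2}:
\[
0^\pm=V_L^\pm,\quad n^\pm=V_{\beta/2+L}^\pm,\quad
[r]=V_{r\beta/2n+L}\ \ (0<r<n),\quad T_i^\pm=V_L^{T_i,\pm}.
\]
Extend the notation by $[-r]=[r]=[r+2n]$, $[0]=0^+\oplus0^-$ and $[n]=n^+\oplus n^-$. By part (2), fusion with $0^-$ reverses all signs, the modules $n^\pm$ are invertible, and for $0<r,r'<n$,
\begin{gather*}
[r]\boxtimes[r']=[r+r']\oplus[r-r'],\qquad 0^\pm\boxtimes[r]=[r],\qquad n^\pm\boxtimes[r]=[n-r],\\
[r]\boxtimes T_i^\pm=T_{i+r}^+\oplus T_{i+r}^- .
\end{gather*}

Part (2) also gives $n^+\boxtimes T_{1+n}^+=T_1^\epsilon$ for one sign $\epsilon$. The automorphism $e_{j\beta}\mapsto(-1)^je_{j\beta}$ of $V_L^+$ exchanges $n^+$ with $n^-$, and $T_1^\pm$ with $T_2^\pm$. Therefore
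\begin{equation}\label{signs}
n^+\boxtimes T_{1+n}^\pm=T_1^{\pm\epsilon},\qquad n^+\boxtimes T_{2+n}^\pm=T_2^{\mp\epsilon}.
\end{equation}
Changing $\epsilon$ only interchanges the names $n^\pm$; the naming in \cite{A2} has $\epsilon=+$.

Applying \eqref{signs} twice shows that $n^+\boxtimes n^+$ is $0^+$ for even $n$ and $0^-$ for odd $n$. Conjugation preserves lowest weights, so it sends $T_i^\pm$ to $T_{i+c}^\pm$ for some $c\in\Z/2$. Conjugating \eqref{signs} forces $c\equiv n$. Frobenius reciprocity now gives the products of two modules $T_i^\pm$, and the table is complete.

\subsection{Fusion rules for Virasoro and $W$-algebras}\label{S3.6}

Let $H$ be a simple, simply connected compact group of type $A$, $D$ or $E$, with root lattice $L$. Let $K=H/Z(H)$. Then $\cA_L$ is the level one loop group net of $H$ \cite{PS,Bi}, and $V_L^K$ is the $W$-algebra of central charge $\rank L$ \cite{FKRW}. For $H=SU(2)$, the net $\cA_L^K$ is the Virasoro net with $c=1$ \cite{Re}. Write $\fh$ for the Lie algebra of $H$. Let $T$ be a maximal torus, with Lie algebra $\ft=\R\otimes L$ and Weyl group $\mathsf W$.

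Let $\gamma:\R\to H$ be a smooth path from $1$ to $x$ whose derivative is supported in $I$. Conjugation by $\gamma$ in the extended loop group defines an invertible soliton $\iota_\gamma$. Loops supported in $I$ are implemented in $M$, so the class of $\iota_\gamma$ depends only on $x$. Moreover
\[
\iota_\gamma\iota_{\gamma'}=\iota_{\gamma\gamma'},\qquad
\al_k\iota_\gamma\al_k^{-1}=\iota_{k\gamma k^{-1}} .
\]
For $\Lambda\in\ft$, let $\cF_\Lambda$ be the Fock representation of charge $\Lambda$ of the Heisenberg subnet $\cA_L^T\supset\cB$. A path in $T$ shifts these charges \cite{BMT}. Thus, for a suitable sign of the exponential map $e:\ft\to T$ with kernel $L$,
\begin{equation}\label{fock}
\cH_x=\bigoplus_{e(\Lambda)=x}\cF_\Lambda\qquad(x\in T).
\end{equation}
In particular, the center of $H$ gives each untwisted sector exactly once.

By Proposition \ref{lattice}(1), we may therefore identify $X$ with $H$. Composition becomes multiplication, and $K$ acts by conjugation. The stabilizer $K_x=Z_H(x)/Z(H)$ is connected, because $H$ is simply connected. Let $\fh_x$ be its Lie algebra.

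\begin{lem}\label{charge}
The extension $\hat K_x$ has a canonical splitting over $\fh_x$. For these splittings, $\fh_x\cap\fh_y$ acts trivially on the line $\cV_{x,y}^{xy}$. For $x\in T$, the set $\Irr_x$ consists of the irreducible $\fh_x$-modules $\sigma_\Lambda$ with an extreme weight $\Lambda$ such that $e(\Lambda)=x$.
\end{lem}

\begin{proof}
For $\xi\in\fh_x$, the soliton $\iota_\gamma$ restricts to an untwisted representation of the $U(1)$-current $\xi$. Let $Q(\xi)$ be its charge operator. This definition is compatible with equivalences of solitons and with the action of $K$.

The centralizer of $\xi$ in $H$ is connected, so we may take $\gamma$ inside it. Then $\iota_\gamma$ commutes with the automorphisms generated by $\xi(0)$, and
\[
Q(\xi)=\xi(0)+c(\xi,\gamma),
\]
where $c(\xi,\gamma)$ is a fixed multiple of $\int\langle\xi,\gamma^{-1}d\gamma\rangle$. So $Q(\xi)$ lifts $\xi$ to the Lie algebra of $\hat K_x$. We have $c(\xi,\gamma\gamma')=c(\xi,\gamma)+c(\xi,\gamma')$ for paths centralizing $\xi$. Hence these lifts act trivially in \eqref{act}.

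Now let $x\in T$. For $\xi\in\ft$, the operator $Q(\xi)$ equals $\langle\xi,\Lambda\rangle$ on $\cF_\Lambda$. The map $Q$ therefore differs from any Lie algebra splitting by a $K_x$-invariant function on $\fh_x$ that is linear on $\ft$. Such a function is a character of $\fh_x$, so $Q$ is itself a splitting.

Consider the characters of the maximal torus of $\hat K_x$ that restrict to the identity on $U(1)$. By \eqref{fock} they are exactly the $\Lambda$ with $e(\Lambda)=x$. Highest weight theory gives the last assertion.
\end{proof}

Put $\Pi_\Lambda=\Pi(e(\Lambda),\sigma_\Lambda)$, and let $C_x$ be the conjugacy class of $x$ in $H$.

\begin{thm}\label{W}
{\rm(1)} The irreducible representations of $\cA_L^K$ are the $\Pi_\Lambda$ with $\Lambda\in\ft/\mathsf W$. The representation $\Pi_\Lambda$ is the one generated by the lowest vector of $\cF_\Lambda$.

\noindent{\rm(2)} Let $x=e(\Lambda)$, $y=e(\Lambda')$ and $z=xkyk^{-1}$. If $K_x\cap kK_yk^{-1}$ is connected, as it always is for $H=SU(n)$, then the integrand of $\Pi_\Lambda\boxtimes\Pi_{\Lambda'}$ at $k$ is
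\[
\bigoplus_{\upsilon\in\Irr_z}
\Hom_{\fh_x\cap\fh_{kyk^{-1}}}\bigl(\sigma_\Lambda\otimes k\sigma_{\Lambda'},\upsilon\bigr)\otimes\Pi(z,\upsilon).
\]

\noindent{\rm(3)} If $x$ and $y$ are regular, then
\[
\Pi_\Lambda\boxtimes\Pi_{\Lambda'}\cong
\int^\oplus_{\{\Lambda''\in\ft/\mathsf W\,\mid\,e(\Lambda'')\in C_xC_y\}}\mu\,\Pi_{\Lambda''}\,d\Lambda'' ,
\]
where $d\Lambda''$ is Lebesgue measure. The multiplicity is $\mu=1$ for $H=SU(2)$, and $\mu=\infty$ otherwise.
\end{thm}

\begin{proof}
The list in (1) follows from Theorem \ref{main}(1) and Lemma \ref{charge}. By \eqref{dec} and \eqref{fock}, $\cF_\Lambda$ contains $\Pi_\Lambda$ once. Its other constituents are representations $\Pi_{\Lambda'}\subset\cF_{\Lambda'}$ such that $\Lambda$ is a nonextreme weight of $\sigma_{\Lambda'}$. These have $|\Lambda'|>|\Lambda|$, so their energy exceeds $|\Lambda|^2/2$. The lowest vector therefore lies in $\Pi_\Lambda$.

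Part (2) is \eqref{fusion} combined with Lemma \ref{charge}. For $SU(n)$, the group in question is the image of a centralizer in $U(n)$. That centralizer is a product of unitary groups, hence connected.

In (3) we have $K_x=K_y=T/Z(H)$. If a noncentral $t$ lies in $T\cap kTk^{-1}$, then $k\in Z_H(t)N_H(T)$. Only finitely many centralizers $Z_H(t)$ occur, so $K_x\cap kK_yk^{-1}$ is trivial outside a closed null set.

The image of the differential of the multiplication $C_x\times C_y\to H$ is the orthogonal complement of the common centralizer in $\fh$. So this map is a submersion almost everywhere, and $z$ is regular for almost every $k$. For such $k$, the integrand contains once each $\Pi_{\Lambda''}$ with $e(\Lambda'')$ conjugate to $z$, and nothing else.

On an open set of full measure, $k\mapsto C_z$ is thus a submersion from $T\backslash H/T$ to the space of conjugacy classes. By Sard's theorem, the image of this open set contains almost every class in $C_xC_y$. The image of $dk$ is therefore equivalent to Lebesgue measure on these classes.

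The fibres have dimension $\dim H-3\rank H$. This is positive unless $H=SU(2)$, and then $\mu=\infty$. For $SU(2)$, write $\Lambda=p\beta$ and $\Lambda'=q\beta$, where $\beta$ is a root. A double coset is specified by the angle $\phi\in[0,\pi]$ between the two rotation axes, and
\[
\tfrac12\operatorname{tr}z=\cos2\pi p\,\cos2\pi q-\sin2\pi p\,\sin2\pi q\,\cos\phi .
\]
This is injective in $\phi$, so $\mu=1$.
\end{proof}

For $SU(2)$ we have $\Pi_{p\beta}=L(1,p^2)$, and part (3) is the formula \eqref{vir}.

\end{document}
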